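\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\V}{\mathbf V}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cond}{cond}
\DeclareMathOperator{\cof}{cof}

\begin{document}

\title[Oscillatory Brascamp--Lieb inequalities]{Weighted $L^2$ estimates from convex potentials, and applications to oscillatory Brascamp--Lieb inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The oscillatory Brascamp--Lieb conjecture asks for scale-critical multilinear $L^2$ bounds for extension operators and oscillatory integrals of arbitrary codimension. These bounds are known with a loss of $\lambda^\eps$ and, for extension operators, with a logarithmic loss. We prove the conjecture, with no loss, for every simple Brascamp--Lieb datum, and reduce the loss to a power of $\log\log\lambda$ for all other data. We also prove the endpoint Kakeya--Brascamp--Lieb inequality for $C^2$ submanifolds, for all data. The weights that we use are minors of the Hessian of a convex function, and they can be carried from coarse to fine scales with summable errors.
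\end{abstract}

\maketitle

\section{Introduction}

Let $L_j:\R^n\to\R^{n_j}$, $1\le j\le m$, be linear surjections with $n_j\ge1$, and let $p_1,\dots,p_m>0$. We call this datum \emph{finite} if
\begin{equation}\label{finite}
\sum_j p_jn_j=n,\qquad \dim W\le\sum_j p_j\dim L_jW\quad\text{for all subspaces }W\subset\R^n,
\end{equation}
and \emph{simple} if in addition the inequality is strict whenever $W\ne\{0\},\R^n$. By \cite{bcct}, the conditions \eqref{finite} characterize the validity of the Brascamp--Lieb inequality
$$\int_{\R^n}\prod_j (h_j\circ L_j)^{p_j}\lesssim\prod_j\Big(\int h_j\Big)^{p_j},\qquad h_j\ge0.$$

This inequality has two oscillatory versions. Write $V_j^0:=\ker L_j$. A \emph{$(\delta,M)$-graph} is a set
$$S_j=\{\xi+\varphi_j(\xi):\ \xi\in (V_j^0)^\perp,\ |\xi|\le M\},$$
where $\varphi_j:(V^0_j)^\perp\to V^0_j$ is $C^2$ with $\|d\varphi_j\|_\infty\le\delta$ and $\|d^2\varphi_j\|_\infty\le M$. We give $S_j$ the push-forward $\mu_j$ of Lebesgue measure, and set $E_jf(x):=\int_{S_j}e^{ix\cdot\xi}f\,d\mu_j$. The first version is
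\begin{equation}\label{ext}
\int_{B(0,R)}\prod_j|E_jf_j|^{2p_j}\lesssim\Theta(R)\prod_j\|f_j\|_2^{2p_j},\qquad R\ge1,
\end{equation}
where $\Theta$ records a possible loss. For the second, let $\phi_j$ be smooth real phases on $\R^n\times\R^{n_j}$ with $d_x\nabla_\xi\phi_j(0,0)=L_j$, let $a_j\in C_c^\infty$, and set
$$T_j^\lambda f(x):=\int_{\R^{n_j}}e^{i\lambda\phi_j(x,\xi)}a_j(x,\xi)f(\xi)\,d\xi.$$
One then asks for
\begin{equation}\label{osc}
\int_{\R^n}\prod_j|T_j^\lambda f_j|^{2p_j}\lesssim\Theta(\lambda)\,\lambda^{-n}\prod_j\|f_j\|_2^{2p_j},\qquad\lambda\ge1.
\end{equation}
The \emph{oscillatory Brascamp--Lieb conjecture} (see \cite{bbfl}, \cite{bb}) asserts that for finite data one may take $\Theta=1$, provided that $\delta$ is small and the $a_j$ are supported near the origin. No curvature is assumed, and the flat case is the Brascamp--Lieb inequality itself.

For the Loomis--Whitney datum ($n$ transversal hypersurfaces), Bennett, Carbery and Tao \cite{bct} proved both estimates with $\Theta(R)=R^\eps$. The same loss was obtained for all finite data by Bennett, Bez, Flock and Lee \cite{bbfl}; see also \cite{bb}. In \eqref{ext} it can be lowered to a power of $\log R$, by an argument of Bennett \cite{bennett} combined with the endpoint Kakeya inequalities of Guth \cite{guth} and Zhang \cite{zhang}. For hypersurfaces Tao \cite{tao-off} removed the loss away from the endpoint; this history is surveyed in \cite{bejenaru}. Phases which are linear in $\xi$ are covered, without loss, by the nonlinear Brascamp--Lieb inequality \cite{bbbcf}. Our main results are the following.

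\begin{theorem}[Simple data]\label{simple}
Suppose that the datum is simple. There is a $\delta>0$ such that \eqref{ext} holds with $\Theta=1$ for all $(\delta,M)$-graphs, with a constant depending only on $M$ and the datum. Also, \eqref{osc} holds with $\Theta=1$ if the $a_j$ are supported sufficiently near the origin.
\end{theorem}

\begin{theorem}[General data]\label{general}
For any finite datum the same statements hold with $\Theta(R)=(\log\log(R+100))^C$, where $C$ depends only on the datum.
\end{theorem}

Thus we settle the conjecture for simple data. For non-simple data, of which the Loomis--Whitney datum is one, we improve the loss but do not remove it.

Simple data are plentiful. For instance, let $1\le d<n$, $n_j=d$ and $p_j=n/(md)$. If the $L_j$ are generic, a dimension count shows that each $W$ obeys $\dim L_jW=\min(d,\dim W)$ for all but at most $n^2$ indices $j$. Since $\min(d,\dim W)>\frac dn\dim W$ for $W\neq\{0\},\R^n$, the datum is simple once $m$ is large. For small pieces of $d$-dimensional submanifolds in general position we therefore obtain the global estimate
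$$\Big\|\prod_{j=1}^m|E_jf_j|^{1/m}\Big\|_{L^{2n/d}(\R^n)}\lesssim\prod_{j=1}^m\|f_j\|_2^{1/m}$$
at the scaling exponent $2n/d$.

To get from \eqref{ext} to \eqref{osc} we need the non-oscillatory form of the conjecture, and this we prove in full.

\begin{theorem}[Endpoint curved Kakeya--Brascamp--Lieb inequality]\label{kakeya}
For every finite datum there is a $\delta>0$ with the following property. Let $\pi_{j,\alpha}:\R^n\to\R^{n_j}$ be countably many $C^2$ maps with $\|d\pi_{j,\alpha}-L_j\|_\infty\le\delta$ and $\|d^2\pi_{j,\alpha}\|_\infty\le M$. Then for all $h_{j,\alpha}\ge0$,
$$\int_{B(0,1)}\prod_j\Big(\sum_\alpha h_{j,\alpha}\circ\pi_{j,\alpha}\Big)^{p_j}\lesssim\prod_j\Big(\sum_\alpha\int h_{j,\alpha}\Big)^{p_j},$$
with a constant depending only on $M$ and the datum.
\end{theorem}

Endpoint estimates of this kind were known, by the polynomial method, when the fibres are flat or algebraic \cite{guth}, \cite{zhang}, \cite{zk}. For $C^2$ curves, \cite{tao-off} reaches the endpoint with a logarithmic loss.

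Our argument has features in common with Tao's treatment of weighted $L^2$ convolution estimates \cite{tao}. There the best constant in such an estimate is regarded as a norm on the weight, and is manipulated by comparison and averaging. A norm which is hard to compute is split into a fine-scale and a coarse-scale factor, and the splitting is iterated \cite[\S\S3, 8, 10]{tao}. We too use induction on scales. However, there are about $\log\log R$ stages in the iteration, so a constant lost at each stage already costs a power of $\log R$. We need splittings whose constants tend to $1$.

We get them from a special choice of weights. After dualizing \eqref{ext} against a density $w$, we solve $\det\nabla^2\psi=w$ with $\psi$ convex, and weight a wave which is spread along a subspace $V$ by $\det(\nabla^2\psi|_V)$. This quantity is a Jacobian, so its local averages barely change when $\psi$ is smoothed. One can therefore descend through the scales with summable errors for as long as the smoothed Hessian is not too eccentric. For simple data, eccentricity yields a gain which pays for all the remaining scales.

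Sections \ref{elem}--\ref{convex} contain the general tools and the proof of Theorem \ref{kakeya}. In Section \ref{gen-sec} we prove \eqref{ext} for general data. The descent is carried out in Section \ref{descent} and applied to simple data in Section \ref{simple-sec}. Variable coefficients are treated in Section \ref{var}.

Several ideas are borrowed. Mass transport entered Brascamp--Lieb theory with Barthe \cite{barthe}. Testing a divergence-free positive tensor against the Hessian of a transport potential is the method of Serre \cite{serre}; see also \cite{dp} for Kakeya-type bounds for vector fields. The reduction to linear weighted estimates is that of \cite{guth}, \cite{chv}. Section \ref{gen-sec} adapts the Gaussian induction on scales of \cite{bbbcf}, which goes back to Ball \cite{ball}. Lemma \ref{gap} is a variant of the local boundedness theorem of \cite{bbfl} and the effective form of Lieb's theorem in \cite{bbbcf}, and Section \ref{var} follows \cite{bct}.

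\section{Notation}

We fix a finite datum. Implicit constants may depend on it, on $M$, and on the $\phi_j$ and $a_j$. We write $B_r:=B(0,r)$ and $\langle x\rangle:=(1+|x|^2)^{1/2}$, and set
$$P:=\sum_jp_j,\qquad q_j:=p_j/P,\qquad\kappa:=1-1/P,\qquad k_j:=n-n_j.$$
Then \eqref{finite} becomes
\begin{equation}\label{finite2}
\sum_jq_jk_j=\kappa n,\qquad\sum_jq_j\dim(V_j^0\cap W)\le\kappa\dim W-c_0\quad(W\ne\{0\},\R^n),
\end{equation}
where $c_0\ge0$, and we take $c_0>0$ if the datum is simple. We always have $P\ge1$. If $P=1$ then every $n_j$ equals $n$, and \eqref{ext}, its form \eqref{K} below, and Theorem \ref{kakeya} follow without loss from H\"older's inequality, Plancherel's theorem and a change of variables. Until Section \ref{var} we therefore assume $P>1$. Then for $F\ge0$,
\begin{equation}\label{dual}
\|F\|_{L^P}=\sup_w\int w^\kappa F,
\end{equation}
where $w$ ranges over everywhere positive probability densities.

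For a subspace $V$ we let $\Pi_V$ be the orthogonal projection and $\nabla_V$ the gradient along $V$. If $A$ is a positive semi-definite matrix, $\det(A|_V)$ is the determinant of the associated quadratic form in an orthonormal basis of $V$ (and is $1$ if $V=\{0\}$). If $A$ is positive definite, $\cond A$ is the ratio of its largest and smallest eigenvalues. We write $g_r$ for the centred Gaussian probability density on $\R^n$ of covariance $r^2I$, and $g_r^V(x)$ for the corresponding density on $V$, evaluated at $\Pi_Vx$. Thus $g_r=g_r^Vg_r^{V^\perp}$.

\section{Elementary properties of densities and weights}\label{elem}

Let $S\subset\R^n$ be a compact set carrying a finite measure $\mu$, and let $E$ be its extension operator. Suppose that to each $\xi\in S$ is attached a $k$-dimensional subspace $V(\xi)$, depending continuously on $\xi$, such that
\begin{equation}\label{flat}
|\Pi_{V(\xi)}(\xi'-\xi)|\le M'|\xi'-\xi|^2\qquad(\xi,\xi'\in S).
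\end{equation}
For a $(\delta,M)$-graph we take $V(\xi)$ to be the normal space; then $M'=O(1)$ and $V$ is Lipschitz.

An \emph{$S$-density} is a function $\rho=\int|Ef_\alpha|^2\,d\alpha$, where $\alpha$ ranges over some $\sigma$-finite measure space. We say that it has \emph{mass} at most $\int\|f_\alpha\|_2^2\,d\alpha$. For a weight $\sigma\ge0$ we let $\|\sigma\|_{[S]}$ be the best constant in
$$\int\sigma|Ef|^2\le\|\sigma\|_{[S]}\|f\|_2^2.$$
This norm is monotone in $\sigma$, and $\int\sigma\rho\le\|\sigma\|_{[S]}$ for every density of mass at most $1$. A translate of $Ef$ is the extension of a modulation of $f$. Hence the norm is translation invariant, and the convolution of a density with a probability measure is a density with the same mass bound. For a graph, Plancherel's theorem on planes parallel to its base gives
\begin{equation}\label{planch}
\int_{B(x,r)}\rho\lesssim r^k,\qquad g_r*\rho\lesssim r^{k-n}
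\end{equation}
for densities of mass $O(1)$.

Let $\theta_r(\xi):=cr^{n/2}e^{-r^2|\xi|^2}$, normalized in $L^2(\R^n)$. For $u=Ef$ and $\zeta\in\R^n$ put $u_{r,\zeta}:=E(\theta_r(\cdot-\zeta)f)$. Since $\int\theta_r(\xi-\zeta)\theta_r(\xi'-\zeta)\,d\zeta=e^{-r^2|\xi-\xi'|^2/2}$, we have
\begin{equation}\label{window}
\int u_{r,\zeta}\overline{v_{r,\zeta}}\,d\zeta=g_r*(u\bar v)
\end{equation}
for any two extensions $u,v$. Choose measurably a point $\zeta^*\in S$ nearest to $\zeta$, and write $V_\zeta:=V(\zeta^*)$. The next lemma says that $|u_{r,\zeta}|$ is nearly constant along $V_\zeta$ over distances much less than $r^2$. It is important that the error is again a density.

\begin{lemma}[Near-constancy]\label{const}
Let $\|f\|_2\le1$, $r,D>0$ and $t:=M'D/r^2$. Write $\tilde u_\zeta:=e^{-ix\cdot\zeta^*}u_{r,\zeta}$. There are functions $\varrho_\zeta\ge0$ and an $S$-density $\varrho$ of mass at most $C_n(t^2+t^{2n+6})$ such that $\int\varrho_\zeta\,d\zeta\le g_r*\varrho$ and
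$$|\tilde u_\zeta(x+h)-\tilde u_\zeta(x)|^2+D^2|\nabla_{V_\zeta}\tilde u_\zeta(x+h)|^2+D^4|\nabla^2_{V_\zeta}\tilde u_\zeta(x+h)|^2\le\varrho_\zeta(x)$$
for all $x\in\R^n$ and all $h\in V_\zeta$ with $|h|\le D$.
\end{lemma}

\begin{proof}
By the Sobolev and Poincar\'e inequalities we may take
$$\varrho_\zeta(x):=C\sum_{1\le|\beta|\le n+3}D^{2|\beta|-k}\int_{V_\zeta\cap B_D}|\partial^\beta\tilde u_\zeta(x+h)|^2\,dh,$$
the derivatives being along $V_\zeta$. For $\xi\in S$ we have $|\xi-\zeta^*|\le2|\xi-\zeta|$. By \eqref{flat}, the integrand is therefore $|E(b\,e^{-r^2|\cdot-\zeta|^2/2}f)(x)|^2$, where $b=b_{\zeta,\beta,h}$ obeys
$$|b(\xi)|\lesssim(M'|\xi-\zeta|^2)^{|\beta|}r^{n/2}e^{-r^2|\xi-\zeta|^2/2}.$$
Multiplication by $e^{-r^2|\cdot-\zeta|^2/2}$ corresponds to convolution with a modulation of $g_r$, so the integrand is at most $g_r*|E(bf)|^2(x)$. Finally, $D^{2|\beta|}\int\sup_h|b(\xi)|^2\,d\zeta\lesssim t^{2|\beta|}$ for each $\xi$.
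\end{proof}

Let $K_M(R)$ be the best constant such that
\begin{equation}\label{K}
\Big\|\prod_j\rho_j^{q_j}\Big\|_{L^P(B_R)}\le K_M(R)
\end{equation}
for all $(\delta,M)$-graphs $S_j$ and all $S_j$-densities $\rho_j$ of mass at most $1$. Here $\delta\le1$ will be fixed in the next section. Thus \eqref{ext} holds with $\Theta=K_M^P$. Fix a Schwartz function $\chi$ with $|\chi|\ge1$ on $B_1$ and with Fourier transform supported in $B_1$, and put $\varpi_r:=r^{-n}|\chi(-\cdot/r)|^2$.

\begin{lemma}[Localization]\label{local}
For $r\ge1$, $x\in\R^n$ and densities $\rho_j$ on $(\delta,M)$-graphs,
$$r^{-n}\int_{B(x,r)}\prod_j\rho_j^{p_j}\lesssim K_{M+1}(r)^P\prod_j(\varpi_r*\rho_j(x))^{p_j}.$$
\end{lemma}

\begin{proof}
Take $x=0$, and let $F:=\chi(\cdot/r)E_jf$. Its Fourier transform is supported on the translates, by $v\in V_j^0\cap B_{2/r}$, of the graph of $\varphi_j$ over $|\xi|\le M+1$. Fourier inversion and Cauchy--Schwarz in $v$ bound $|F|^2$ by a density on this larger graph, of mass
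$$O(r^{-k_j}\|F\|_2^2)=O\big(r^{n_j}\,\varpi_r*|E_jf|^2(0)\big).$$
Now integrate in $\alpha$, apply \eqref{K}, and use $\sum p_jn_j=n$.
\end{proof}

\section{Determinants on subspaces}

For a tuple $\V=(V_1,\dots,V_m)$ with $\dim V_j=k_j$ and a positive definite $A$, let
$$\Phi_\V(A):=(\det A)^{-\kappa}\prod_j\det(A|_{V_j})^{q_j}.$$
By \eqref{finite2} this is unchanged when $A$ is multiplied by a scalar.

\begin{lemma}[Closing spectral gaps]\label{gap}
There is a neighbourhood $\mathcal N$ of $(V_1^0,\dots,V_m^0)$ such that the following hold for all $\V\in\mathcal N$ and all $A$.
\begin{itemize}
\item[(i)] $\Phi_\V(A)\gtrsim(\cond A)^{c_0}$.
\item[(ii)] For $0<\eps\le1$ there is an $A'$ with $\cond A'\le\eps^{-n}$ and $\Phi_\V(A')\le e^{C\eps}\Phi_\V(A)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $W$ have dimension $l$, $0<l<n$. By \eqref{finite2}, the ranks $m_j$ of $\Pi_{W^\perp}$ on $V_j^0$ obey
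\begin{equation}\label{ranks}
\sum_jq_jm_j\ge\kappa(n-l)+c_0.
\end{equation}
Singular values are continuous and the Grassmannians are compact. So there are $\mathcal N$ and $c>0$ such that, for each $W$ and each $\V\in\mathcal N$, one can find integers $m_j$ obeying \eqref{ranks} and $m_j$-dimensional subspaces of $V_j$ on which $|\Pi_{W^\perp}v|\ge c|v|$.

Fix an orthonormal eigenbasis of $A$, with eigenvalues $\lambda_1\le\dots\le\lambda_n$, and regard $\Phi_\V(A)$ as a function of the gaps $s_l:=\log(\lambda_{l+1}/\lambda_l)\ge0$. Let $W$ be the span of the first $l$ eigenvectors. On $V_j$ write $A=X+Y$, where $X$ comes from $W$ and $Y$ from $W^\perp$, so that $X(v)\le\lambda_l|v|^2$ and $Y(v)\ge\lambda_{l+1}|\Pi_{W^\perp}v|^2$. We vary $s_l$ by scaling the top $n-l$ eigenvalues. Then
$$\partial_{s_l}\log\det(A|_{V_j})=\tr\big((X+Y)^{-1}Y\big).$$
The eigenvalues of $(X+Y)^{-1}Y$ lie in $[0,1]$, and by the min-max principle at least $m_j$ of them are at least $1-Ce^{-s_l}$. From \eqref{ranks} we conclude that
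$$\partial_{s_l}\log\Phi_\V(A)\ge c_0-Ce^{-s_l}.$$
Integrating from $s=0$, where $\Phi_\V=1$, gives (i). For (ii), replace each $s_l$ by $\min(s_l,\log\frac1\eps)$.
\end{proof}

We fix $\delta$ so small that all tuples of normal spaces to $(\delta,M)$-graphs lie in $\mathcal N$. Call a tuple $\V$ \emph{$\eps$-balanced} if
$$\inf_A\Phi_\V(A)\ge1-\eps\qquad\text{and}\qquad\Big\|\sum_jq_j\Pi_{V_j}-\kappa I\Big\|\le\eps.$$

\begin{corollary}[Balancing]\label{balance}
Let $\eps>0$ be small, and let $\mathcal N'\subset\mathcal N$ have diameter $O(\eps^{2n+2})$. There is a matrix $A_0$ with $I\le A_0\le\eps^{-2n}I$ such that $A_0^{1/2}\V$ is $O(\eps)$-balanced for every $\V\in\mathcal N'$.
\end{corollary}

\begin{proof}
On the compact set $\{I\le A\le\eps^{-2n}I\}$ the functions $\Phi_\V$, $\V\in\mathcal N'$, agree up to factors $1+O(\eps^2)$. Let $A_0$ minimize one of them on this set. By Lemma \ref{gap}(ii), applied with $\eps^2$, we get for all $\V\in\mathcal N'$ and all $A$ that
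$$\Phi_{A_0^{1/2}\V}(A)=\frac{\Phi_\V(A_0^{1/2}AA_0^{1/2})}{\Phi_\V(A_0)}\ge1-C\eps^2.$$
Take $A=I+\eps H$ with $H$ symmetric and $\|H\|\le1$. The logarithm of the left-hand side is $\eps\tr\big(H(\sum q_j\Pi_{A_0^{1/2}V_j}-\kappa I)\big)+O(\eps^2)$, and the second condition follows.
\end{proof}

\section{Convex potentials}\label{convex}

A convex function $\psi$ has a second-order Taylor expansion almost everywhere; we write $\nabla^2\psi$ for the resulting Hessian. We use the following standard facts \cite{brenier}, \cite{mccann1}, \cite{mccann2}.
\begin{itemize}
\item[(a)] If $w>0$ and $\gamma$ are probability densities on $\R^n$, there is a convex $\psi:\R^n\to\R$ whose gradient pushes $w$ forward to $\gamma$, and $\gamma(\nabla\psi)\det\nabla^2\psi=w$ almost everywhere. If $\gamma$ is uniform on $B_1$, then $\psi$ is $1$-Lipschitz.
\item[(b)] If $\psi$ is convex on an open convex set $\Omega\subset\R^k$ and $h\ge0$, then $\int_\Omega h(\nabla\psi)\det\nabla^2\psi\le\int_{\R^k}h$.
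\item[(c)] The distributional Hessian of a convex function dominates $\nabla^2\psi\,dx$.
\end{itemize}
Weights built from $\nabla^2\psi$ are set equal to zero where the expansion does not exist.

\begin{lemma}[Factorization]\label{factor}
Let $G,F_{j,\alpha}\ge0$. Suppose that for every probability density $w>0$ there are weights $\sigma_{j,\alpha}\ge0$ with $\iint F_{j,\alpha}\sigma_{j,\alpha}\,dx\,d\alpha\le N_j$, such that $\prod_j\inf_\alpha\sigma_{j,\alpha}^{q_j}\ge G^{1-\kappa}w^\kappa$ almost everywhere. Then
$$\int G\prod_j\Big(\int F_{j,\alpha}\,d\alpha\Big)^{p_j}\le\prod_jN_j^{p_j}.$$
\end{lemma}

\begin{proof}
We have $w^\kappa G^{1/P}\prod(\int F_{j,\alpha}\,d\alpha)^{q_j}\le\prod(\int F_{j,\alpha}\sigma_{j,\alpha}\,d\alpha)^{q_j}$. Integrate, and use H\"older's inequality and \eqref{dual}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kakeya}]
Given $w$, use (a) to find a convex $1$-Lipschitz $\psi$ with $\det\nabla^2\psi=|B_1|w$, and put
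$$\sigma_{j,\alpha}(x):=\chi_{B_1}(x)\det\big(\nabla^2\psi(x)|_{\ker d\pi_{j,\alpha}(x)}\big).$$
If $\delta$ is small, Lemma \ref{gap}(i) gives $\prod\inf_\alpha\sigma_{j,\alpha}^{q_j}\gtrsim w^\kappa$ on $B_1$. By Lemma \ref{factor} it remains to show that $\int(h\circ\pi)\sigma\lesssim\int h$, where we have dropped the subscripts.

For small $\delta$ the map $x\mapsto(\Pi_{V^0}x,\pi(x))$ is a diffeomorphism, and its inverse $\Gamma(t,y)$ has bounded first and second derivatives. The columns of $\partial_t\Gamma$ span $\ker d\pi$ and have Gram determinant $\sim1$. Thus
$$\int(h\circ\pi)\sigma\lesssim\int h(y)\int_{|t|<1}\det\big(\partial_t\Gamma^T\,\nabla^2\psi(\Gamma)\,\partial_t\Gamma\big)\,dt\,dy.$$
Now $\psi$ is a supremum of affine functions of slope at most $1$. So for $C$ large, the function $\Psi(t):=\psi(\Gamma(t,y))+C|t|^2$ is convex and $O(1)$-Lipschitz on $|t|<1$. By the chain rule, $\nabla^2\Psi\ge\partial_t\Gamma^T\,\nabla^2\psi(\Gamma)\,\partial_t\Gamma$ wherever the right-hand side exists. By (b), the inner integral is $O(1)$.
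\end{proof}

For flat fibres and balanced tuples, transporting to a Gaussian gives a constant close to $1$.

\begin{lemma}[Nearly sharp Kakeya inequality]\label{sharp}
Let $\eps$ be small. Suppose that $F_{j,\alpha}\ge0$ is invariant under translations by $V_{j,\alpha}$, and that every tuple $(V_{j,\alpha_j})_j$ is $\eps$-balanced. Let $F_j:=\int F_{j,\alpha}\,d\alpha$. Then for $T>0$ and $T':=(1-C\eps)T$,
$$\int g_{T'}\prod_jF_j^{p_j}\le(1+O(\eps))\prod_j\Big(\int g_TF_j\Big)^{p_j}.$$
\end{lemma}

\begin{proof}
Let $\gamma:=g_{1-C\eps}$. If $C$ is large, every $\eps$-balanced tuple obeys
$$\prod_j(g_T^{V_j^\perp})^{q_j}\ge(1-O(\eps))g_{T'}^{1-\kappa},\qquad\prod_j(g_1^{V_j})^{q_j}\ge(1-O(\eps))\gamma^\kappa,$$
as one sees by comparing the quadratic forms in the exponents. Given $w$, let $\nabla\psi$ push $w$ forward to $\gamma$, and attach to a subspace $V$ the weight
$$\sigma_V:=g_T^{V^\perp}\cdot g_1^V(\nabla\psi)\det(\nabla^2\psi|_V).$$
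By (a) and the lower bound on $\Phi_\V$, we have $\prod\sigma_{V_j}^{q_j}\ge(1-O(\eps))g_{T'}^{1-\kappa}w^\kappa$. By (b), the function $g_1^V(\nabla\psi)\det(\nabla^2\psi|_V)$ has integral at most $1$ on each translate of $V$. Hence $\int F\sigma_V\le\int Fg_T$ for every $V$-invariant $F\ge0$. Now apply Lemma \ref{factor}.
\end{proof}

\section{Estimates for general data}\label{gen-sec}

\begin{proposition}\label{loglog}
We have $K_M(R)\lesssim(\log\log(R+100))^C$ for every $M$.
\end{proposition}

The idea is to cut the surfaces into $\eps^{-O(1)}$ pieces to which Lemma \ref{sharp} applies. Each stage of the iteration then costs $1+O(\eps)$, and we can afford $\eps$ to be the reciprocal of the number of stages.

\begin{proof}
Let $\eps:=c/\log\log(R+100)$ with $c$ small. We may lose any factor $\eps^{-O(1)}$. Cover each $S_j$ by $\eps^{-O(1)}$ compact pieces of diameter $\eps^{2n+2}$. By Cauchy--Schwarz it suffices to treat one tuple of pieces, each of which we translate to contain the origin. We make the change of variables $x\mapsto A_0^{1/2}x$ from Corollary \ref{balance}, and keep the name $S_j$ for the transformed pieces. Now all tuples of normal spaces are $O(\eps)$-balanced, $S_j\subset B_1$, \eqref{flat} holds with $M'\lesssim\eps^{-2n}$, and \eqref{planch} holds up to a factor $\eps^{-O(1)}$. The ball $B_R$ is mapped into $B_{R_0}$, where $R_0:=\eps^{-n}R$.

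Let $r_0:=\eps^{-C_1}$ with $C_1$ large, and put
$$r_{i+1}:=r_i^{5/4},\qquad D_i:=r_i^{3/2},\qquad R_{i+1}:=R_i+D_i.$$
Let $J$ be the first index with $r_J^2\ge R_0$. Then $J\lesssim1/\eps$ and $R_J\lesssim R_0$. Define the finite quantities
$$K_i:=\sup\Big\|\prod_j(g_{r_i}*\rho_j)^{q_j}\Big\|_{L^P(B_{R_i})},$$
the supremum being over $S_j$-densities of mass at most $1$. Since $S_j\subset B_1$, every density obeys
$$\rho\lesssim\rho*\langle\cdot\rangle^{-n-1}\lesssim r_0^n\,g_{r_0}*(\rho*\langle\cdot\rangle^{-n-1}).$$
It is thus enough to prove that
\begin{equation}\label{steps}
K_i\le(1+O(\eps))K_{i+1}\quad(i<J),\qquad K_J\le\eps^{-O(1)}.
\end{equation}

We begin with the first estimate. Write $r=r_i$, $D=D_i$ and $T:=(r_{i+1}^2-r^2)^{1/2}$. By \eqref{window}, $g_r*\rho_j=\int|u_{r,\zeta}|^2\,d\zeta$; here and below we suppress $j$ and $\alpha$, and integrate over $\alpha$ together with $\zeta$. For $y\in\R^n$, let $F^y_\zeta(x)$ be the minimum of $|u_{r,\zeta}|^2$ over the closed disc in $x+V_\zeta$ of radius $D/2$ centred at the point nearest to $y$. This function of $x$ is $V_\zeta$-invariant. Put $F_j^y:=\int F_\zeta^y\,d\zeta$. Since $D/T\ge r^{1/4}$, each such disc carries all but $O(\eps)$ of the mass of $g_T(\cdot-y)$ on its plane, and so
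\begin{equation}\label{flux}
\int g_T(x-y)F_j^y(x)\,dx\le(1+O(\eps))\,g_{r_{i+1}}*\rho_j(y).
\end{equation}
In the other direction, Lemma \ref{const} gives $|u_{r,\zeta}|^2\le(1+\eps)F_\zeta^y+2\eps^{-1}\varrho_\zeta$ on $B(y,D/2)$, with $t\lesssim\eps^{-2n}r^{-1/2}$. If $C_1$ is large, we therefore have densities $\varrho_j$ of mass at most $\eps^{1/q_j}$, independent of $y$, such that
$$h_j:=(g_r*\rho_j-g_r*\varrho_j)_+\le(1+\eps)F_j^y\quad\text{on }B(y,D/2).$$
Lemma \ref{sharp} and \eqref{flux} yield
$$\int_{B(y,D/2)}g_{T'}(x-y)\prod_jh_j(x)^{p_j}\,dx\le(1+O(\eps))\prod_j(g_{r_{i+1}}*\rho_j(y))^{p_j}.$$
Integrating over $y\in B_{R_{i+1}}$, we get $\|\prod h_j^{q_j}\|_{L^P(B_{R_i})}\le(1+O(\eps))K_{i+1}$. As $q_j\le1$,
$$\prod_j(g_r*\rho_j)^{q_j}\le\prod_jh_j^{q_j}+\sum_j(g_r*\varrho_j)^{q_j}\prod_{j'\ne j}(g_r*\rho_{j'})^{q_{j'}}.$$
Hence $K_i\le(1+O(\eps))K_{i+1}+m\eps K_i$, and the last term can be absorbed.

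For the second estimate in \eqref{steps}, take $r=r_J$ and $D=2R_J$, so that $t\lesssim\eps^{-2n}$. Let $F_\zeta(x)$ be the maximum of $|u_{r,\zeta}|^2$ over the disc in $x+V_\zeta$ of radius $R_J$ centred at the point nearest the origin, and let $F_j:=\int F_\zeta\,d\zeta$. Then $g_r*\rho_j\le F_j$ on $B_{R_J}$. On each disc, Lemma \ref{const} gives $F_\zeta\le2(|u_{r,\zeta}|^2+\varrho_\zeta)$. So \eqref{planch} implies $\int g_{R_J}F_j\le\eps^{-O(1)}R_J^{-n_j}$. We conclude by Lemma \ref{sharp} with $T=R_J$ and the identity $\sum p_jn_j=n$.
\end{proof}

\section{Descending from coarse to fine scales}\label{descent}

In this section $S$ is a single $(\delta,M)$-graph of codimension $k$, and $\psi$ is a convex $1$-Lipschitz function on $\R^n$. Let $\omega:=ce^{-\langle x\rangle}$ have integral $1$, and set
$$\omega_r:=r^{-n}\omega(\cdot/r),\qquad\psi_r:=\psi*\omega_r,\qquad A_r:=\nabla^2\psi_r.$$
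We assume that the $A_r$ are positive definite. Since the distributional Hessian of $\psi$ is non-negative,
\begin{equation}\label{slow}
A_r(x)\le e^{|x-y|/r}A_r(y).
\end{equation}
Now let $r_0$ be a large constant and $r_{i+1}:=r_i^{5/4}$. Given $R$, choose $J\ge1$ with $r_J\ge R$. Put $b:=1/(10n(n+2))$, and define
$$G_i:=\{x\in B_R:\ \cond A_{r_l}(x)\le r_l^b\text{ for all }i\le l\le J\},$$
so that $G_0\subset G_1\subset\dots\subset G_{J+1}=B_R$. Our weights are
$$\sigma_i(x):=\chi_{G_{i+1}+B_{10r_i}}(x)\,\min_{\xi\in S}\det(A_{r_i}(x)|_{V(\xi)}),\qquad0\le i\le J.$$
Note that the support of $\sigma_i$ is constrained only by scales coarser than $r_i$.

\begin{proposition}\label{weight}
We have $\|\sigma_i\|_{[S]}\lesssim1$, uniformly in $i$, $J$, $R$ and $\psi$.
\end{proposition}

When $k=0$ this is Plancherel's theorem, so assume $k\ge1$. Choose smooth $0\le\chi_i\le1$, equal to $1$ on $G_i+B_{r_i}$ and supported in $G_i+B_{3r_i}$, with $|\nabla^l\chi_i|\lesssim r_i^{-l}$ for $l\le2$. Then $\chi_i\le\chi_{i+1}$. For $u=Ef$ with $\|f\|_2\le1$, consider
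$$\mathcal E_i(r,s):=\iint\chi_i(x)\,|u_{r,\zeta}(x)|^2\det(A_s(x)|_{V_\zeta})\,d\zeta\,dx.$$
The main point is that this quantity hardly depends on $r$ and $s$, once these are somewhat smaller than $r_i$. The error is measured by the cruder weight
$$\nu_i:=\chi_{G_i+B_{10r_i}}(\tr A_{r_i})^k.$$

\begin{lemma}[Change of scale]\label{change}
Let $i+2\le J$, $L:=r_{i+2}$ and $\eta:=L^{-1/(5n+10)}$. Then
$$|\mathcal E_{i+2}(r_i,r_i)-\mathcal E_{i+2}(r_{i+1},r_{i+1})|\lesssim\eta\,\|\nu_{i+2}\|_{[S]}.$$
\end{lemma}

\begin{proof}
Drop the subscript $i+2$. Let $r$ be either $r_i$ or $r_{i+1}$, so that $L^{16/25}\le r\le L^{4/5}=\eta^{n+2}L$, and let $\ell:=\eta L$. We first replace $\psi_r$ by the smoother function $\psi_\ell$, and then remove the dependence of the wave on $r$.

\emph{Step 1: local bounds for $\psi$.} Fix $x_0$ and let $\Lambda:=\tr A_L(x_0)$. We claim that on $B(x_0,2L)$, after subtracting a supporting affine function of $\psi$ at $x_0$,
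\begin{equation}\label{psi}
|\psi_s-\psi|\lesssim\Lambda Ls,\qquad|\nabla^l\psi_s|\lesssim\Lambda Ls^{1-l}\qquad(s\le L/10,\ l=1,2,3).
\end{equation}
The subtraction changes neither $A_s$ nor $\psi_s-\psi$, as $\omega$ is even. The mean $\mu(t)$ of $\psi$ over the sphere of radius $t$ about $x_0$ is now convex in $t$ and vanishes at $0$. By the divergence theorem and the definition of $\Lambda$,
$$\mu(t)\le t\mu'(t)\lesssim t^{2-n}\Delta\psi(B(x_0,t))\lesssim t^{2-n}e^{t/L}\Lambda L^n$$
for almost every $t$. Since $\psi$ is non-negative and convex, its Lipschitz constant on $B(x_0,t)$ is $O(t^{-1}\sup_{B(x_0,2t)}\psi)=O(t^{-1}\mu(4t))$. Thus $|\nabla\psi(x)|\lesssim\Lambda Le^{5|x-x_0|/L}$ for almost every $x\in\R^n$, and \eqref{psi} follows on convolving with $\omega_s$ and its derivatives.

\emph{Step 2: smoothing the potential.} We show that
\begin{equation}\label{step2}
|\mathcal E(r,r)-\mathcal E(r,\ell)|\lesssim\eta\|\nu\|_{[S]}.
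\end{equation}
Split $\chi=\sum_Q\chi^Q$ by a partition of unity adapted to boundedly overlapping balls $Q$ of radius $L$, centred in the support of $\chi$. Fix $Q=B(x_0,L)$ and use the notation of Step 1. By \eqref{slow}, $\nu\sim\Lambda^k$ on $2Q$. Fix $\zeta$ and a translate $Y$ of $V_\zeta$ which meets $Q$. For the moment all derivatives and integrals are taken in $Y$.

Let $H:=\chi^Q|u_{r,\zeta}|^2$. Apply Lemma \ref{const} with $D=4L\lesssim r^2$, so that $\varrho$ has mass $O(1)$. It gives
$$\sup_Y|\nabla^2H|\lesssim L^{-2}\inf_{Y\cap2Q}(|u_{r,\zeta}|^2+\varrho_\zeta)\lesssim L^{-2-k}\int_{Y\cap2Q}(|u_{r,\zeta}|^2+\varrho_\zeta).$$
Let $\Psi_t:=(1-t)\psi_\ell+t\psi_r$ for $0\le t\le1$. The cofactor matrix of a Hessian is symmetric and divergence-free, so two integrations by parts give
$$\frac d{dt}\int_YH\det\nabla^2\Psi_t=\int_Y(\psi_r-\psi_\ell)\tr\big(\cof(\nabla^2\Psi_t)\,\nabla^2H\big).$$
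Here the cofactor matrix is non-negative. The convex function $\Psi_t+\frac\Lambda2|x-x_0|^2$ has gradient $O(\Lambda L)$ on $Q$, so by (b),
$$\int_{Y\cap Q}\tr\cof(\nabla^2\Psi_t)\le\Lambda^{-1}\int_{Y\cap Q}\det(\nabla^2\Psi_t+\Lambda I)\lesssim\Lambda^{k-1}L^k.$$
Also $|\psi_r-\psi_\ell|\lesssim\eta\Lambda L^2$ by \eqref{psi}. Combining these bounds,
$$\Big|\int_YH\,(\det\nabla^2\psi_r-\det\nabla^2\psi_\ell)\Big|\lesssim\eta\int_{Y\cap2Q}\nu\,(|u_{r,\zeta}|^2+\varrho_\zeta).$$
Integrate over $Y$ and $\zeta$ and sum over $Q$. The result is $O(\eta\int\nu\cdot g_r*(|u|^2+\varrho))$, which gives \eqref{step2}.

\emph{Step 3: removing the window.} Let $\tau(\xi)$ be the orthogonal projection of $\bigwedge^k\R^n$ onto the line $\bigwedge^kV(\xi)$. It is Lipschitz in $\xi$, and $\det(A|_{V(\xi)})=\tr(\tau(\xi)\bigwedge^kA)$. Let $F:=\chi\bigwedge^kA_\ell$. By \eqref{psi},
$$|F|+L|\nabla F|\lesssim\eta^{-n-1}\nu.$$
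Consider the matrix-valued wave $U:=E(\tau f)$. The difference $\tau(\zeta^*)u_{r,\zeta}-U_{r,\zeta}$ is the extension of a function which is $O(|\xi-\zeta|\theta_r(\xi-\zeta)|f(\xi)|)$. So the integral in $\zeta$ of its squared norm is a density of mass $O(r^{-2})$. By Cauchy--Schwarz and \eqref{window},
$$\mathcal E(r,\ell)=\int\tr\big((g_r*F)\,U\big)\bar u+O\big(r^{-1}\eta^{-n-1}\|\nu\|_{[S]}\big).$$
Next, $|g_r*F-F|$ is bounded by $O(rL^{-1}\eta^{-n-1})$ times an average of translates of $\nu$. Both $r^{-1}$ and $r/L$ are at most $\eta^{n+2}$, so translation invariance of the norm gives
$$\mathcal E(r,\ell)=\int\tr(FU)\,\bar u+O(\eta\|\nu\|_{[S]}).$$
The integral here is the same for both values of $r$. Together with \eqref{step2} this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{weight}]
Let $e_i$ be the supremum of $\mathcal E_{i+1}(r_i,r_i)$ over $\|f\|_2\le1$. Write $d_i:=\min_\xi\det(A_{r_i}|_{V(\xi)})$. By \eqref{window},
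$$\mathcal E_{i+1}(r_i,r_i)\ge\int|u|^2\;g_{r_i}*(\chi_{i+1}d_i).$$
By \eqref{slow} and $11r_i\le r_{i+1}$ we have $g_{r_i}*(\chi_{i+1}d_i)\gtrsim\sigma_i$. Moreover $\cond A_{r_i}\lesssim r_i^b$ on the support of $\nu_i$, so that $\nu_i\lesssim r_i^{bn}\sigma_i$. Hence
\begin{equation}\label{compare}
\|\sigma_i\|_{[S]}\lesssim e_i,\qquad\|\nu_i\|_{[S]}\lesssim r_i^{bn}e_i\qquad(0\le i\le J).
\end{equation}

Suppose first that $i=J-1$ or $i=J$. Then $\chi_{i+1}$ is supported in the ball $Q:=B_{4L}$, where $L:=r_{i+1}\le r_i^2$. Since $\psi_{r_i}$ is $1$-Lipschitz, (b) shows that $\det(A_{r_i}|_{V_\zeta})$ has integral $O(1)$ on every translate $Y$ of $V_\zeta$. By Lemma \ref{const},
$$\sup_{Y\cap Q}|u_{r_i,\zeta}|^2\lesssim L^{-k}\int_{Y\cap2Q}(|u_{r_i,\zeta}|^2+\varrho_\zeta).$$
Integrating over $Y$ and $\zeta$ and using \eqref{planch}, we get $e_i\lesssim1$.

Now let $i+2\le J$. The integrands are non-negative, so $\mathcal E_{i+1}(r_i,r_i)\le\mathcal E_{i+2}(r_i,r_i)$. In Lemma \ref{change} we have $\eta=r_{i+2}^{-2bn}$, and so that lemma and \eqref{compare} give
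$$e_i\le e_{i+1}+Cr_{i+2}^{-bn}e_{i+2}.$$
Since $\prod_i(1+Cr_i^{-bn})$ converges, all the $e_i$ are $O(1)$.
\end{proof}

\section{Estimates for simple data}\label{simple-sec}

\begin{proposition}\label{bounded}
If the datum is simple, then $K_M(R)\lesssim1$ for every $M$.
\end{proposition}

\begin{proof}
Let $\rho_j$ be $S_j$-densities of mass at most $1$, and let $w>0$ be a probability density. By \eqref{dual} we must bound the integral over $B_R$ of $\Xi:=w^\kappa\prod\rho_j^{q_j}$. With $r_i$ as in the previous section, use (a) to find a convex $1$-Lipschitz $\psi$ with
$$\det\nabla^2\psi=|B_1|\sum_{i\ge0}2^{-i-1}\,w*\omega_{r_i}.$$
The function $\det^{1/n}$ is monotone and concave on non-negative matrices, and $w*\omega_{r_i}$ varies by a bounded factor on balls of radius $r_i$. So by (c) and Jensen's inequality,
\begin{equation}\label{detlower}
\det A_{r_i}\gtrsim2^{-i}\,w*\omega_{r_i}.
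\end{equation}
Let $G_i$ be as before, and let $\sigma_{j,i}$ be the weights associated with $S_j$. We partition $B_R$ into the sets $X_0:=G_1$ and $X_i:=G_{i+1}\setminus G_i$, $1\le i\le J$.

By \eqref{slow}, $\cond A_{r_i}\gtrsim r_i^b$ on $X_i+B_{r_i}$; for $i=0$ this is trivial, as $r_0$ is a constant. Lemma \ref{gap}(i) and \eqref{detlower} therefore give
\begin{equation}\label{gain}
(w*\omega_{r_i})^\kappa\lesssim2^i\,r_i^{-bc_0}\prod_j\sigma_{j,i}^{q_j}\qquad\text{on }X_i+B_{r_i}.
\end{equation}
On the other hand, H\"older's inequality and Lemma \ref{local} dispose of the fine scales:
$$r_i^{-n}\int_{B(x,r_i)}\Xi\lesssim K_{M+1}(r_i)\,(w*\omega_{r_i}(x))^\kappa\prod_j(\varpi_{r_i}*\rho_j(x))^{q_j}.$$
We integrate this over $x\in X_i+B_{r_i}$. By \eqref{gain} and H\"older's inequality,
$$\int_{X_i}\Xi\lesssim2^i\,r_i^{-bc_0}K_{M+1}(r_i)\prod_j\Big(\int\sigma_{j,i}\cdot\varpi_{r_i}*\rho_j\Big)^{q_j}.$$
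Each $\varpi_{r_i}*\rho_j$ is a density of mass $O(1)$, so the product is $O(1)$ by Proposition \ref{weight}. By Proposition \ref{loglog}, $K_{M+1}(r_i)\lesssim(1+i)^C$. Since $c_0>0$ and $r_i$ grows doubly exponentially, the sum over $i$ is $O(1)$.
\end{proof}

Simplicity was used only to make the exponent $bc_0$ in \eqref{gain} positive. For other data an eccentric Hessian need not yield any gain, and this is why we obtain only Theorem \ref{general} for them.

\section{Variable coefficients}\label{var}

Propositions \ref{loglog} and \ref{bounded} give the assertions about \eqref{ext}. To finish the proofs of Theorems \ref{simple} and \ref{general}, we show that \eqref{osc} holds with $\Theta(\lambda)=K_{M+1}(\lambda^{1/2})^P$ for some $M$. We may assume that $\lambda$ is large. Put $R:=\lambda^{1/2}$, and for the moment drop the index $j$ and write $d=n_j$.

For $y$ near the origin let $\Sigma_y(\xi):=\nabla_x\phi(y,\xi)$. Since $d_\xi\Sigma_0(0)=L^T$, this map parameterizes part of a $(\delta,M)$-graph when $\xi$ is near the origin, uniformly in $y$. By Taylor's theorem, the function
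$$(s,\xi)\mapsto a(y+s/R,\xi)\exp i\big(\lambda\phi(y+s/R,\xi)-\lambda\phi(y,\xi)-Rs\cdot\Sigma_y(\xi)\big)$$
has bounded derivatives of all orders for $|s|\le2$. We cut it off in $s$ and expand it in a Fourier series. For $|z|\le R$ this gives
$$|T^\lambda f(y+z/\lambda)|^2\lesssim\rho_y(z):=\sum_{l\in\Z^n}\langle l\rangle^{n+1}|E_{y,l}f(z)|^2,$$
where
$$E_{y,l}f(z):=\int e^{iz\cdot\Sigma_y(\xi)}e^{i\lambda\phi(y,\xi)}b_l(y,\xi)f(\xi)\,d\xi,$$
and the $b_l$ are supported near $\xi=0$ and decay rapidly in $l$ together with their $\xi$-derivatives. In particular $\rho_y$ is a density on the graph.

Take a real $\beta\in C_c^\infty([-1,1]^d)$ with $\sum_{\tau\in\Z^d}\beta(\cdot-\tau)^2=1$. Expanding each $\beta(R\xi-\tau)f$ in a Fourier series, we get
$$f=\sum_{\tau,v\in\Z^d}c_{\tau,v}f_{\tau,v},\qquad f_{\tau,v}:=R^{d/2}\beta(R\xi-\tau)e^{-iRv\cdot\xi},\qquad\sum|c_{\tau,v}|^2\sim\|f\|_2^2.$$
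Only those $\tau$ with $\tau/R$ near the origin contribute. Let $\pi_\tau(y):=\nabla_\xi\phi(y,\tau/R)$. Substituting $\xi=(\tau+\xi')/R$ and integrating by parts in $\xi'$, we obtain
$$|E_{y,l}f_{\tau,v}(z)|\lesssim_N R^{-d/2}\langle l\rangle^{-N}\langle z/R\rangle^N\langle R\pi_\tau(y)-v\rangle^{-N}.$$
With $\chi$ as in Lemma \ref{local}, the Fourier transform of $\chi(\cdot/R)E_{y,l}f_{\tau,v}$ is supported within $O(1/R)$ of $\Sigma_y(\tau/R)$, and these balls have bounded overlap. We use Plancherel's theorem in $\tau$ and Cauchy--Schwarz in $v$, with $N$ large, to conclude that
$$\varpi_R*\rho_y(0)\lesssim\sum_\tau h_\tau(\pi_\tau(y)),\qquad h_\tau(t):=R^{-d}\sum_v|c_{\tau,v}|^2\langle Rt-v\rangle^{-N}.$$
Observe that $\sum_\tau\int h_\tau\lesssim\lambda^{-d}\|f\|_2^2$.

We now restore the index $j$. The functions $T_j^\lambda f_j$ are supported near the origin, so for a small ball $B$ about the origin, Lemma \ref{local} gives
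\begin{align*}
\int\prod_j|T_j^\lambda f_j|^{2p_j}&\lesssim\int_BR^{-n}\int_{B_R}\prod_j\rho_{j,y}(z)^{p_j}\,dz\,dy\\
&\lesssim K_{M+1}(R)^P\int_B\prod_j\Big(\sum_\tau h_{j,\tau}(\pi_{j,\tau}(y))\Big)^{p_j}dy.
\end{align*}
If the supports of the $a_j$ are small enough, $d\pi_{j,\tau}$ is as close to $L_j$ on $2B$ as we please. Cutting off $\pi_{j,\tau}(y)-\pi_{j,\tau}(0)-L_jy$ smoothly outside $B$, we obtain maps on $\R^n$ which satisfy the hypotheses of Theorem \ref{kakeya}, uniformly in $\tau$ and $\lambda$. The last integral is therefore
$$\lesssim\prod_j(\lambda^{-n_j}\|f_j\|_2^2)^{p_j}=\lambda^{-n}\prod_j\|f_j\|_2^{2p_j}.$$
This proves \eqref{osc}, and with it Theorems \ref{simple} and \ref{general}. \qed

\end{document}
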